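# On the Parallel Complexity of High-Dimensional Convex Optimization in the ℓ1/ℓ∞ Setting via Non-smooth Proximal Terms and Sparse Sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many rounds of parallel gradient queries are needed to minimize a convex function in high dimension? For every fixed $p\in(1,\infty)$, polynomially many queries per round are known to give essentially no gain over one query in the $\ell_p$ setting. The $\ell_1$ setting was left with a polynomial gap, which we close. If the gradient is Hölder continuous with exponent $\kappa\in[0,1]$, the optimal number of rounds is $\epsilon^{-2/(1+5\kappa)}$ up to logarithmic factors. Thus non-smooth problems need $\epsilon^{-2}$ rounds, while smooth problems can be solved in $\epsilon^{-1/3}$ rounds, fewer than the $\epsilon^{-1/2}$ of accelerated methods. Both the number of rounds and the number of queries of our method are polylogarithmic in the dimension. Non-smooth $\ell_1$ proximal terms enter both proofs, as a trust region in the method and as the pieces of the hard instance.

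## 1 Introduction

We study the convex optimization problem

$$\min\ f(x)\quad\text{s.t.}\quad x\in X,\tag{1}$$

where $X$ is a nonempty closed convex subset of $B_1^d\triangleq\{x\in\mathbb R^d:\|x\|_1\le1\}$ and $d\ge2$. The objective belongs to the class $\mathcal F_\kappa$ of convex functions whose gradient is $\kappa$-Hölder from $\ell_1$ to $\ell_\infty$ (Assumption 1). The case $\kappa=0$ is non-smooth optimization, and $\kappa=1$ is smooth optimization. When many gradients can be evaluated simultaneously, the relevant cost is the number of rounds.

**Definition 1.** A *$K$-parallel method* is a randomized algorithm that queries at most $K$ points in each round, chosen using the answers from earlier rounds. For $\epsilon\in(0,1/2)$, let $\mathcal N_\kappa(\epsilon,d,K)$ be the least number of rounds in which some $K$-parallel method, for $X=B_1^d$ and every $f\in\mathcal F_\kappa$, finds $x\in X$ with $f(x)-\min_Xf\le\epsilon$ with probability at least $2/3$.

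With one query per round, accelerated methods [14] need

$$\tilde{\mathcal O}\big(\epsilon^{-2/(1+3\kappa)}\big)\tag{2}$$

rounds, where a tilde hides powers of $\log(d/\epsilon)$. In high dimension, (2) is optimal for deterministic sequential methods [10].

The study of $K>1$ goes back to Nemirovski [13]. In the Euclidean setting, parallel queries do not help when $d$ is large [1,3,16], and the known improvements depend polynomially on $d$ [3,5,9]. Diakonikolas and Guzmán [8] extended the negative result to every fixed $p\in(1,\infty)$ and every $\kappa$. For $p=1$ their lower bounds do not match (2). For non-smooth objectives the resulting gap is

$$\tilde\Omega(\epsilon^{-2/3})\le\mathcal N_0\le\tilde{\mathcal O}(\epsilon^{-2}).\tag{3}$$

The obstacle is that a random sign vector has correlation $\pm1$ with every vertex of $B_1^d$, so sparse queries expose the hidden directions of the usual hard instances. To our knowledge, (3) has not been improved, and no method was known to beat (2) without a polynomial factor in $d$.

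This paper determines the exponent for every $\kappa$.

- We give a method (Corollary 1) that uses $\tilde{\mathcal O}(\epsilon^{-8})$ queries per round and
$$\tilde{\mathcal O}\big(\epsilon^{-2/(1+5\kappa)}\big)\tag{4}$$
rounds. This improves on (2) for every $\kappa>0$. For smooth objectives the number of rounds is $\mathcal O(\epsilon^{-1/3}\log^2(d/\epsilon))$.
- We prove that (4) is optimal up to logarithmic factors when $K$ is polynomial in $d$ and $d\ge\tilde\Omega(\epsilon^{-6/(1+5\kappa)})$ (Corollary 2). For $\kappa=0$ the lower bound is $\Omega(\epsilon^{-2})$, which closes (3).

For $\kappa>2/3$, the bound (4) is smaller than an $\ell_1$ lower bound stated in [8]. Remark 3 discusses this discrepancy.

Our starting point is the work of Xie, Bi and Liu [17] on sequential nonconvex stochastic optimization. They use the $\ell_1$ norm itself as a proximal term, either as a squared penalty or as a trust region, and control all errors in $\ell_\infty$. We use both the penalty and the trust region. Our hard instance is a maximum of $\ell_1$ proximal terms with hidden centers. Their slopes saturate in each coordinate, so a sparse query learns little. In our method, an $\ell_1$ trust region absorbs the part of a step that the samples cannot cover. The minibatch bound of [17] keeps the number of samples polylogarithmic in $d$.

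Several other ingredients have precedents. The outer scheme is an accelerated level method [2,12], and its round count follows the pattern of ball-oracle acceleration [4,6]. Reweighting one set of queries to obtain gradients at nearby points is due to Carmon et al. [5], who use Gaussian samples. Slowly moving entropic iterates are exploited for matrix games in [11]. The shifted maximum and the wall in our lower bound come from [13] and [3,8]. The new ingredients in the method are a Poisson smoothing, in the spirit of Maurey's sparsification [15], and a bound on its total intensity along the whole run.

Section 2 states the assumptions and reduces (1) to a feasibility problem. Section 3 presents the method, and Section 4 analyzes it. Section 5 proves the lower bound, and Section 6 concludes.

## 2 Assumptions and discussion of the feasible region

**Assumption 1.** The function $f:\mathbb R^d\to\mathbb R$ is convex, and
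$$\|\nabla f(x)-\nabla f(y)\|_\infty\le\|x-y\|_1^\kappa\qquad\forall x\ne y.$$
If $\kappa=0$, then $f$ need not be differentiable, and $\nabla f$ denotes a fixed selection of subgradients.

A Hölder constant $L$ and a radius $D$ are handled by replacing $\epsilon$ with $\epsilon/(LD^{1+\kappa})$. Convexity gives $f(y)-f(x)\le\langle\nabla f(y),y-x\rangle$, so Assumption 1 implies

$$0\le f(y)-f(x)-\langle\nabla f(x),y-x\rangle\le\|y-x\|_1^{1+\kappa}.\tag{5}$$

**Assumption 2.** A query at any $x\in\mathbb R^d$ returns $f(x)$ and $\nabla f(x)$. The set $X$ is known, and only oracle calls are charged.

This is the usual oracle model [8,13]. In particular, queries may lie outside $X$.

### 2.1 Reduction to the simplex

Let $n\triangleq2d$, let $\Delta_n$ be the probability simplex, and let $B\triangleq[I,-I]$, so that $B\Delta_n=B_1^d$. Define
$$b(x)\triangleq f(0)+\langle\nabla f(0),x\rangle,\qquad h(q)\triangleq f(Bq)-b(Bq).$$
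Then $h$ satisfies Assumption 1 on $\mathbb R^n$, and

$$0\le h(q)\le\|q\|_1^{1+\kappa},\qquad\|\nabla h(q)\|_\infty\le\max\{1,\|q\|_1\}.\tag{6}$$

**Lemma 1.** *Let $\delta\in(0,1]$. Suppose that a $K$-parallel method with $R$ rounds takes a nonempty closed convex $Q\subseteq\Delta_n$ and a level $\tau\ge0$, and returns $y\in Q$. Suppose also that $h(y)\le\tau+12\delta$ with probability at least $9/10$ whenever $\min_Qh\le\tau$. Then (1) can be solved to accuracy $14\delta$, with the same probability, in $R+2$ rounds of at most $(2+1/\delta)^2K$ queries.*

*Proof.* One query at $0$ determines $b$. For all $i,j\in\{0,\dots,\lceil1/\delta\rceil\}$, run the method in parallel with
$$\beta=\min_Xb+i\delta,\qquad Q=\{q\in\Delta_n:Bq\in X,\ b(Bq)\le\beta\},\qquad\tau=j\delta.$$
In a last round, evaluate $f$ at all the points $By$ and keep the best.

Let $Bq^*$ solve (1), with $q^*\in\Delta_n$. Since $0\le h\le1$ on $\Delta_n$, both $h(q^*)$ and $b(Bq^*)-\min_Xb$ lie in $[0,1]$. Hence some run has $0\le\beta-b(Bq^*)\le\delta$ and $0\le\tau-h(q^*)\le\delta$. If that run succeeds, then $f(By)\le\beta+\tau+12\delta\le f(Bq^*)+14\delta$. ∎

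**Notation.** Logarithms are natural unless a base is shown. Minima, maxima, square roots and inequalities of vectors are componentwise. $N\sim\mathrm{Poi}(\mu)$ means that the $N_i$ are independent Poisson variables with means $\mu_i$. The function $\omega(q)\triangleq\sum_iq_i\log(nq_i)$ takes values in $[0,\log n]$ on $\Delta_n$.

## 3 A dimension-insensitive parallel first-order method

Fix an integer $T\ge2$ and $\delta\in(0,1]$, and set

$$\begin{gathered}
\alpha\triangleq T^{-1},\qquad\theta\triangleq T^{-5/2},\qquad\eta\triangleq T^{-(1+5\kappa)/2},\\
R\triangleq\lceil T\log(nT^3)\rceil,\qquad W\triangleq\big(1+\lceil\log_2R\rceil\sqrt{\log n}\big)^2,\\
M\triangleq2200W^2,\qquad J\triangleq\lceil8M^2\delta^{-2}\log n\rceil+1,\qquad m\triangleq40J(J+R).
\end{gathered}\tag{7}$$

Since $n\ge4$, we have $R\ge7$ and $W\ge20$. The trust region $\mathcal T(\bar z)$ and the affine model $\hat\ell$ in the following scheme are specified in Sections 3.1 and 3.2.

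> **Algorithm 1** (Parallel level method)
>
> **Step 1.** Set $C=Q$, $z=y=\arg\min_C\omega$ and $w=0$.
>
> **Step 2.** Perform $R$ rounds of the following form.
>
> **Step 2.1.** Set $\bar z=z$, $w\leftarrow\max\{w,\bar z\}$, $\mu=T^2w$ and $x=(1-\alpha)y+\alpha\bar z$. Draw $J$ batches, each of $m$ independent vectors $N\sim\mathrm{Poi}(\mu)$. Query $h$ and $\nabla h$ at all the points $x+\theta(N-\mu)$.
>
> **Step 2.2.** While $z\in\mathcal T(\bar z)$, build $\hat\ell$ from an unused batch and do one of the following.
> - *Descent.* If $\hat\ell(z)\le\tau+6\delta$, set $y\leftarrow(1-\alpha)y+\alpha z$ and end the round.
> - *Cut.* Otherwise, set $C\leftarrow C\cap\{q:\hat\ell(q)\le\tau+5\delta\}$ and $z\leftarrow\arg\min_C\omega$.
>
> **Step 3.** Output $y$. If $C$ becomes empty, or a batch is needed and none is left, stop early and output $y$.

Step 2.2 makes no oracle calls, and $y$ always belongs to $Q$. We call the successive values of $z$ the *centers*.

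### 3.1 Choice of the trust region

Decompose
$$z-\bar z=a+u,\qquad a\triangleq\min\{z,2\bar z\}-\bar z,\qquad u\triangleq\max\{z-2\bar z,0\}.$$
Note that $|a_i|\le\bar z_i$. With the convention $0/0=0$, define

$$\mathcal T(\bar z)\triangleq\Big\{z\in\Delta_n:\ \sum_ia_i^2/\bar z_i\le6\alpha,\quad\|u\|_1\le2\alpha\Big\}.\tag{8}$$

The part $a$ will be handled by reweighting the samples. The part $u$ may lie on coordinates that are almost never sampled, so it is confined to an $\ell_1$ trust region as in [17].

If $z$ minimizes $\omega$ over a closed convex $C\subseteq\Delta_n$, then $\mathrm{KL}(q\|z)\le\omega(q)-\omega(z)$ for all $q\in C$ [7]. The sets $C$ in Algorithm 1 are nested. By the Hellinger and Pinsker inequalities, any center $z$ and any later center $z'$ therefore satisfy

$$\max\Big\{\|\sqrt{z'}-\sqrt z\|_2^2,\ \tfrac12\|z'-z\|_1^2\Big\}\le\omega(z')-\omega(z).\tag{9}$$

**Lemma 2.** *Every run of Algorithm 1 has the following properties.*

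1. *If a center $z$ of the current round is outside $\mathcal T(\bar z)$, then $\omega(z)-\omega(\bar z)>\alpha$.*
2. *At all times, $\|w\|_1\le W$.*

*Proof.* Put $r_i=\sqrt{z_i}-\sqrt{\bar z_i}$. Factoring a difference of squares gives $|a_i|\le(1+\sqrt2)\sqrt{\bar z_i}\,|r_i|$, so $a_i^2/\bar z_i\le6r_i^2$. Also
$$2r_i^2-(z_i-2\bar z_i)=(\sqrt{z_i}-2\sqrt{\bar z_i})^2\ge0,$$
so $u_i\le2r_i^2$. Hence $\|r\|_2^2\le\alpha$ implies $z\in\mathcal T(\bar z)$, and item 1 follows from (9).

For item 2 we use the Rademacher–Menshov argument. Let $v^t$ be the vector $\sqrt{\bar z}$ of round $t+1$, and let $k=\lceil\log_2R\rceil$. For $0\le j<k$, define a vector $V^j\ge0$ by
$$(V_i^j)^2=\sum_{s\ge0}\big(v_i^{(s+1)2^j}-v_i^{s2^j}\big)^2,$$
where the sum includes the terms for which both rounds exist. By (9) and telescoping, $\|V^j\|_2^2\le\log n$.

The binary expansion of $t<2^k$ writes $v^t-v^0$ as a sum of such increments, at most one for each $j$. Thus $v^t\le v^0+\sum_jV^j$ for every $t$, and the same bound holds for $\sqrt w$. It follows that $\|w\|_1^{1/2}\le1+k\sqrt{\log n}$. ∎

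### 3.2 Choice of the model

For $\mu\ge0$ and $N\sim\mathrm{Poi}(\mu)$, define
$$h_\mu(q)\triangleq\mathbb E\,h(q+\theta(N-\mu)),\qquad g_\mu(q)\triangleq\mathbb E\,\nabla h(q+\theta(N-\mu)).$$
Taking expectations shows that (5) holds with $(h_\mu,g_\mu)$ in place of $(f,\nabla f)$. The next lemma shows that the smoothing error depends on the total intensity but not on the dimension.

**Lemma 3.** *For all $\mu,\mu'\ge0$ and $q\in\mathbb R^n$,*
$$h(q)\le h_\mu(q),\qquad|h_{\mu'}(q)-h_\mu(q)|\le3\theta^{1+\kappa}\|\mu'-\mu\|_1.$$

*Proof.* Let $\nu\ge0$, $\lambda=\|\nu\|_1$ and $N\sim\mathrm{Poi}(\nu)$. Then $h_{\mu+\nu}(q)=\mathbb E\,h_\mu(q+\theta(N-\nu))$. Since $N-\nu$ has mean zero, (5) gives
$$0\le h_{\mu+\nu}(q)-h_\mu(q)\le\theta^{1+\kappa}\,\mathbb E(\|N\|_1+\lambda)^{1+\kappa}\le\theta^{1+\kappa}(3\lambda+4\lambda^2).$$
The last step uses $t^{1+\kappa}\le t+t^2$ and $\|N\|_1\sim\mathrm{Poi}(\lambda)$.

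Apply this bound $j$ times with increment $\nu/j$, and let $j\to\infty$. The result is
$$0\le h_{\mu+\nu}-h_\mu\le3\theta^{1+\kappa}\lambda.$$
The first claim follows because $h_0=h$. The second follows by comparing both $\mu$ and $\mu'$ with $\min\{\mu,\mu'\}$. ∎

In Step 2.2, put
$$x'\triangleq x+\alpha a,\qquad\mu'\triangleq\mu+\alpha a/\theta=\mu+T^{3/2}a.$$
Since $|a_i|\le\bar z_i\le w_i$, we have $0\le\mu'\le2\mu$. Also $x'=(1-\alpha)y+\alpha\min\{z,2\bar z\}$, so $\|x'\|_1\le1$. The exact model is the tangent

$$\ell(q)\triangleq h_{\mu'}(x')+\langle g_{\mu'}(x'),q-x'\rangle.\tag{10}$$

Because $x'-\theta\mu'=x-\theta\mu$, both expectations in (10) are over points of the form $P=x+\theta(N-\mu)$, now with $N\sim\mathrm{Poi}(\mu')$. They can therefore be estimated by reweighting the queries of Step 2.1. The likelihood ratio is
$$\varrho(N)\triangleq\prod_{i:\mu_i>0}e^{\mu_i-\mu_i'}(\mu_i'/\mu_i)^{N_i},$$
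with $0^0=1$. For a batch $N^1,\dots,N^m$ with query points $P^1,\dots,P^m$, set

$$\hat\ell(q)\triangleq\frac1m\sum_{j=1}^m\varrho(N^j)\big[h(P^j)+\langle\nabla h(P^j),q-x'\rangle\big].\tag{11}$$

We use the following minibatch bound [17, Lemma 4], which is a form of Nemirovski's inequality. For i.i.d. mean-zero vectors $\zeta^j\in\mathbb R^n$,

$$\mathbb E\Big\|\frac1m\sum_{j=1}^m\zeta^j\Big\|_\infty^2\le\frac{e^2\log n}{m}\,\mathbb E\|\zeta^1\|_\infty^2.\tag{12}$$

**Lemma 4.** *Condition on everything that Algorithm 1 has used before it opens a batch. Then*
$$\max_{\Delta_n}|\ell|\le M,\qquad\mathbb P\Big[\max_{\Delta_n}|\hat\ell-\ell|>\delta\Big]\le\frac{4J}{m}.$$

*Proof.* Under this conditioning, $x,x',\mu,\mu'$ are fixed and the batch is i.i.d. $\mathrm{Poi}(\mu)$. Let $\Gamma\in\mathbb R^n$ list the values of one summand of (11) at the vertices of $\Delta_n$. Then $\mathbb E\Gamma$ lists the values of $\ell$ there. By (6),
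$$\|\Gamma\|_\infty\le3\varrho(N)Z(N)^2,\qquad Z(N)\triangleq1+\theta\|\mu\|_1+\theta\|N\|_1.$$

The Poisson mass function gives $\mathbb E[\varrho(N)^2Z(N)^4]=e^\chi\,\mathbb EZ(N'')^4$. Here $N''\sim\mathrm{Poi}(\mu'')$ with $\mu_i''=(\mu_i')^2/\mu_i\le4\mu_i$, and by (8),
$$\chi=\sum_i\frac{(\mu_i'-\mu_i)^2}{\mu_i}\le T\sum_i\frac{a_i^2}{\bar z_i}\le6.$$

A Poisson variable with mean $\lambda$ has fourth moment at most $(\lambda+2)^4$. Lemma 2 gives $\theta\|\mu\|_1\le W$. Minkowski's inequality then yields $(\mathbb EZ(N'')^4)^{1/4}\le5W+3\le6W$, and so
$$\mathbb E\|\Gamma\|_\infty^2\le9e^6(6W)^4\le M^2.$$

The absolute value of an affine function attains its maximum over $\Delta_n$ at a vertex. This proves the first claim. By (12) and Markov's inequality, the probability in the second claim is at most $4e^2M^2\log n/(m\delta^2)\le4J/m$. ∎

## 4 Convergence and complexity analysis

Throughout this section we assume

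$$\eta W\le\delta.\tag{13}$$

In particular $\eta\le\delta/20$. Since $\theta^{1+\kappa}T^2=\eta$, Lemmas 2 and 3 show that in every round

$$h\le h_\mu\le h+3\delta.\tag{14}$$

### 4.1 Key lemmas

The smoothing error in (14) is too large to be paid in every round. The first lemma shows that each descent step incurs only an error of order $\alpha\eta$.

**Lemma 5.** *Let $z\in\mathcal T(\bar z)$ and $y^+=(1-\alpha)y+\alpha z$. Then*

$$\ell(q)\le h_\mu(q)+8\alpha\eta\qquad\forall q\in\mathbb R^n,\tag{15}$$

$$h_\mu(y^+)\le(1-\alpha)h_\mu(y)+\alpha\ell(z)+20\alpha\eta.\tag{16}$$

*Proof.* By Cauchy–Schwarz and (8), $\|a\|_1\le\sqrt{6\alpha}$. Since $\theta^\kappa\sqrt\alpha=\eta$, Lemma 3 gives
$$|h_{\mu'}-h_\mu|\le3\theta^\kappa\alpha\|a\|_1\le8\alpha\eta.$$
As $\ell\le h_{\mu'}$, this proves (15).

Next, $y^+-x'=\alpha u$. The $\ell_1$ trust region gives
$$\|\alpha u\|_1^{1+\kappa}\le(2\alpha^2)^{1+\kappa}\le4\alpha T^{-1-2\kappa}\le4\alpha\eta,$$
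where the last step uses $\kappa\le1$. Applying (5) to $h_{\mu'}$, we obtain
$$h_\mu(y^+)\le\ell(y^+)+12\alpha\eta=(1-\alpha)\ell(y)+\alpha\ell(z)+12\alpha\eta.$$
Bounding $\ell(y)$ by (15) gives (16). ∎

Call a model *accurate* if $\max_{\Delta_n}|\hat\ell-\ell|\le\delta$.

**Lemma 6.** *Suppose that $q^*\in Q$ and $h(q^*)\le\tau$. As long as all models are accurate, $q^*$ remains in $C$ and the total number of cuts is at most $J-1$. In particular, the algorithm does not stop early.*

*Proof.* By (14), (15) and accuracy,
$$\hat\ell(q^*)\le\tau+3\delta+8\alpha\eta+\delta\le\tau+5\delta,$$
so no cut removes $q^*$.

If a cut moves the center from $z$ to $z'$, then $\hat\ell(z)-\hat\ell(z')>\delta$. By Lemma 4, $|\hat\ell|\le M+\delta\le2M$ at the vertices of $\Delta_n$. Hence $\|z-z'\|_1>\delta/(2M)$, and (9) shows that $\omega$ increases by more than $\delta^2/(8M^2)$. Since $0\le\omega\le\log n$, there are at most $J-1$ cuts.

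A round uses one batch for each cut and at most one more, so $J$ batches suffice. ∎

### 4.2 Analysis of Algorithm 1

**Theorem 1.** *Suppose that Assumptions 1 and 2 and condition (13) hold, and that $\min_Qh\le\tau$. With probability at least $9/10$, the output of Algorithm 1 satisfies $h(y)\le\tau+12\delta$.*

*Proof.* Every model leads to a cut or to a descent step. By Lemma 6, the first inaccurate model, if there is one, is among the first $J+R$ models. By Lemma 4, this event has probability at most $(J+R)\cdot4J/m=1/10$. Assume from now on that all models are accurate.

A round without a descent step ends with $z\notin\mathcal T(\bar z)$. By Lemma 2, it raises $\omega$ by more than $1/T$. There are thus at most $T\log n$ such rounds, and at least $R-T\log n\ge3T\log T$ descent steps.

At a descent step we have $\ell(z)\le\tau+7\delta$, so (16) gives
$$h_\mu(y^+)-\tau-8\delta\le(1-\alpha)\big(h_\mu(y)-\tau-8\delta\big).$$

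Let $y^t,w^t,\mu^t$ be the values after round $t$, with $w^0=\mu^0=0$. Define
$$E_t\triangleq\max\{h_{\mu^t}(y^t)-\tau-8\delta,\ 0\}.$$
Then $E_0\le1$ by (6). By Lemma 3,
$$E_t\le c_t\big(E_{t-1}+3\eta\|w^t-w^{t-1}\|_1\big),$$
where $c_t=1-\alpha$ if round $t$ has a descent step and $c_t=1$ otherwise.

The vectors $w^t$ are nondecreasing, so the norms of their increments sum to $\|w^R\|_1\le W$. Therefore
$$E_R\le(1-\alpha)^{3T\log T}+3\eta W\le T^{-3}+3\delta\le4\delta,$$
where we used $T^{-3}\le\eta\le\delta$. Finally, $h(y^R)\le h_{\mu^R}(y^R)\le\tau+12\delta$. ∎

**Corollary 1.** *Let $\mathcal L\triangleq\log(d/\epsilon)$. For every $\kappa\in[0,1]$, problem (1) can be solved to accuracy $\epsilon$ with probability at least $9/10$ in*
$$\mathcal O\Big(\mathcal L\,\big(\mathcal L^3/\epsilon\big)^{2/(1+5\kappa)}\Big)$$
*rounds, with at most $K_0=\epsilon^{-8}\mathcal L^{\mathcal O(1)}$ queries per round. The constants are absolute.*

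*Proof.* Take $\delta=\epsilon/14$ and $T=\lceil(A\mathcal L^3/\epsilon)^{2/(1+5\kappa)}\rceil$ for a constant $A\ge3$. Then $\eta\le\epsilon/(A\mathcal L^3)$ and $W=\mathcal O(\mathcal L^3\log^2A)$. Hence (13) holds when $A$ is a large enough absolute constant.

With this choice, $R=\mathcal O(T\mathcal L)$, and both $R$ and $J$ are $\tilde{\mathcal O}(\epsilon^{-2})$. Algorithm 1 thus makes $Jm=\tilde{\mathcal O}(\epsilon^{-6})$ queries per round. Now apply Theorem 1 and Lemma 1. ∎

**Remark 1.** The exponent can be read from the parameters. In a typical round the center moves by about $T^{-1/2}$, so the point at which a gradient is needed moves by about $T^{-3/2}$. A sum of $T^2$ random spikes of height $\theta=T^{-5/2}$ fluctuates on this scale. Its smoothing error is of order $T^2\theta^{1+\kappa}=T^{-(1+5\kappa)/2}$.

## 5 Lower bounds

### 5.1 Choice of the hard instance

In this section $T\ge3$ is odd, and we use the new parameters
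$$\Lambda\triangleq\log(20KT^2),\qquad\gamma\triangleq\frac1{8\sqrt T},\qquad\sigma\triangleq\frac\gamma T,\qquad\theta\triangleq\frac{\gamma}{2048\Lambda T^2}.$$
Define the Huber function $H$ and a clipping function $c$ by
$$H(t)\triangleq\begin{cases}t^2/(2\theta),&|t|\le\theta,\\|t|-\theta/2,&|t|>\theta,\end{cases}\qquad c(t)\triangleq t-\mathrm{sgn}(t)H(t).$$
Then $H$ is even, $c$ is odd, and $|c(t)|\le\min\{|t|,\theta/2\}$. Checking the two cases gives

$$c(t)^2\le2\theta H(t).\tag{17}$$

The function $\phi\triangleq c+H$ has derivative $\max\{-1,\min\{1,1+2t/\theta\}\}$. It is therefore convex, and it satisfies $\phi(t)\le t+t^2/\theta$. Outside $(-\theta,0)$ it equals $|t+\theta/2|-\theta/2$.

Draw $\xi^1,\dots,\xi^T$ independently and uniformly from $\{\pm1\}^d$. Write $\mathcal H(x)\triangleq\sum_iH(x_i)$ and apply $c$ componentwise. For $1\le k\le T$, define

$$u_k(x)\triangleq\sum_i\phi(\xi_i^kx_i)-k\sigma=\langle\xi^k,c(x)\rangle+\mathcal H(x)-k\sigma.\tag{18}$$

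Up to a constant and the rounding of its corners, $u_k$ is the proximal term $\|x+\frac\theta2\xi^k\|_1$. It depends on $\xi^k$ only through $\langle\xi^k,c(x)\rangle$, in which each coordinate contributes at most $\theta/2$. We also add the wall $u_0(x)\triangleq2\mathcal H(x)-4\gamma$.

For $1\le t\le T$, let
$$f_t(x)\triangleq\frac{\theta^\kappa}4\ \max_{p\in\Delta_{t+1}}\Big\{\sum_{k=0}^tp_ku_k(x)-\frac\sigma4\|p\|_2^2\Big\},\qquad f\triangleq f_T.$$
The maximizer $p(x)$ is the Euclidean projection of $2u(x)/\sigma$ onto the simplex. Two consequences will be used:

- $p_k(x)=0$ whenever $u_k(x)\le\max_ju_j(x)-\sigma/2$.
- The value of the maximum lies in $[\max_ju_j(x)-\sigma/4,\ \max_ju_j(x)]$.

**Lemma 7.** *The function $f$ is differentiable and belongs to $\mathcal F_\kappa$. Moreover, $\|\nabla f\|_\infty\le\theta^\kappa/2$.*

*Proof.* Since $f$ is a maximum of convex functions, it is convex. The maximizer is unique, so Danskin's theorem gives $\nabla f=\frac{\theta^\kappa}4\sum_kp_k\nabla u_k$.

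For every $k$ we have $\|\nabla u_k\|_\infty\le2$, which gives the gradient bound. We also have
$$\|\nabla u_k(x)-\nabla u_k(y)\|_\infty\le\frac2\theta\|x-y\|_1.$$
Projections are nonexpansive, so
$$\|p(x)-p(y)\|_1\le\frac{2(T+1)}\sigma\|u(x)-u(y)\|_\infty\le\frac{8T^2}\gamma\|x-y\|_1.$$
Since $2/\theta+16T^2/\gamma\le3/\theta$, we conclude that
$$\|\nabla f(x)-\nabla f(y)\|_\infty\le\frac{\theta^\kappa}4\min\Big\{4,\frac{3\|x-y\|_1}\theta\Big\}\le\|x-y\|_1^\kappa.\qquad∎$$

**Lemma 8.** *Let $x\in\mathbb R^d$ and $1\le t\le T$. Suppose that*

$$|\langle\xi^k,c(x)\rangle|\le\frac\sigma8\sqrt{\frac{\mathcal H(x)}{8\gamma}}\qquad\text{for all }k\ge t.\tag{19}$$

*Then $f=f_t$ in a neighborhood of $x$, and $f(x)\ge-\theta^\kappa\gamma/2$.*

*Proof.* Suppose first that $\mathcal H(x)\le8\gamma$. Then (18) and (19) give $u_k(x)\le u_t(x)-3\sigma/4$ for all $k>t$. They also give $u_T(x)\ge-\gamma-\sigma/8$.

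Suppose next that $\mathcal H(x)>8\gamma$. The right side of (19) is then at most $\mathcal H(x)/64$. Hence, for $k>t$,
$$u_k(x)\le\tfrac{65}{64}\mathcal H(x)-\sigma,\qquad u_0(x)\ge\tfrac32\mathcal H(x)>0.$$

In both cases, every piece with $k>t$ is more than $\sigma/2$ below the largest piece. By continuity this remains true near $x$, so these pieces receive zero weight there. In both cases we also have $\max_ju_j(x)-\sigma/4\ge-2\gamma$, which gives the bound on $f(x)$. ∎

### 5.2 Analysis of the hard instance

**Theorem 2.** *Let $\kappa\in[0,1]$, $X=B_1^d$ and $d\ge2^{17}\Lambda T^3$. For every $K$-parallel method with at most $T-1$ rounds, the output $\hat x$ satisfies*
$$f(\hat x)-\min_Xf\ge2^{-19}\Lambda^{-\kappa}T^{-(1+5\kappa)/2}$$
*with probability at least $4/5$ over $f$ and the randomness of the method.*

*Proof.* We first bound the optimal value. Let $x_i^*=-\frac1d\,\mathrm{sgn}\big(\sum_k\xi_i^k\big)$, so that $x^*\in B_1^d$. For each $k$, the signs $-d\,\xi_i^kx_i^*$ are independent over $i$, and their mean is
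$$2^{-(T-1)}\binom{T-1}{(T-1)/2}\ge\frac1{\sqrt{2T}}.$$
By Hoeffding's inequality, $\langle\xi^k,x^*\rangle\le-4\gamma$ holds for all $k$, except with probability $Te^{-d/(50T)}\le1/10$.

The bound on $d$ is equivalent to $\|x^*\|_2^2/\theta\le\gamma$. Since $\phi(t)\le t+t^2/\theta$ and $2H(t)\le t^2/\theta$, we obtain $u_k(x^*)\le-3\gamma$ for $0\le k\le T$. Thus, with probability at least $9/10$,

$$\min_Xf\le-3\theta^\kappa\gamma/4.\tag{20}$$

Next, fix the random seed of the method. Consider a simulated run in which round $t$ is answered using $f_t$, and regard the output as a query of round $T$. Each query $x$ of round $t$ in this run is a function of $\xi^1,\dots,\xi^{t-1}$.

For $k\ge t$, Hoeffding's inequality and (17) show that, except with probability $2e^{-\Lambda}$,
$$|\langle\xi^k,c(x)\rangle|\le\sqrt{2\Lambda}\,\|c(x)\|_2\le2\sqrt{\Lambda\theta\mathcal H(x)}=\frac\sigma8\sqrt{\frac{\mathcal H(x)}{8\gamma}}.$$
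By a union bound, (19) holds for all simulated queries, except with probability $2KT^2e^{-\Lambda}=1/10$.

On this event, Lemma 8 and induction on $t$ show that the simulated run coincides with the run on $f$. Lemma 8 also gives $f(\hat x)\ge-\theta^\kappa\gamma/2$. Together with (20), the error is at least $\theta^\kappa\gamma/4$ with probability at least $4/5$. Substituting $\theta=2^{-14}\Lambda^{-1}T^{-5/2}$ and $\gamma=2^{-3}T^{-1/2}$ completes the proof. ∎

**Corollary 2.** *There is an absolute constant $A$ such that, for $d\ge A\epsilon^{-6/(1+5\kappa)}\log(K/\epsilon)$,*
$$\mathcal N_\kappa(\epsilon,d,K)=\Omega\Big(\big(\epsilon\log^\kappa(K/\epsilon)\big)^{-2/(1+5\kappa)}\Big).$$
*If in addition $K_0\le K\le d^{\mathcal O(1)}$, with $K_0$ as in Corollary 1, then*
$$\mathcal N_\kappa(\epsilon,d,K)=\tilde\Theta\big(\epsilon^{-2/(1+5\kappa)}\big).$$

*Proof.* Let $\Lambda_0=\log(K/\epsilon)$, and let $T$ be the largest odd integer not exceeding $(2^{23}\epsilon\Lambda_0^\kappa)^{-2/(1+5\kappa)}$. If there is no such $T\ge3$, the lower bound is a constant and holds because at least one round is needed.

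Otherwise $T\le\epsilon^{-2/(1+5\kappa)}\le\epsilon^{-2}$, which gives $\Lambda\le9\Lambda_0$. Theorem 2 applies with $A=9\cdot2^{17}$, and the error it guarantees is at least $16\epsilon/9$. Hence $\mathcal N_\kappa\ge T$. The second claim follows from Corollary 1. ∎

**Remark 2.** Lemma 8 determines $f$ in a neighborhood of each query. Theorem 2 therefore holds for every local oracle, including those that return higher derivatives where they exist. It also holds for $X=\Delta_{2d}$, by considering $q\mapsto f(Bq)$.

**Remark 3.** For $p=1$, the lower bound stated in [8] has exponent $2/(3+2\kappa)$. This exceeds $2/(1+5\kappa)$ when $\kappa>2/3$, so in that range it is incompatible with Corollary 1.

The cause appears to be a rescaling. The bound comes from an $\ell_\infty$ instance that needs about $N$ rounds to reach accuracy $N^{-\kappa}$ on a unit cube of dimension about $N^3$. The instance is transferred to $B_1^d$ after the cube is shrunk to radius $r\approx N^{-3/2}$. Multiplying the accuracy by $r$ gives the stated exponent. At a fixed Hölder constant, however, the accuracy is multiplied by $r^{1+\kappa}$, which gives the exponent $2/(3+5\kappa)$. This is consistent with our results, and it leaves the case $\kappa=0$ unchanged. None of our proofs relies on [8].

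## 6 Conclusion

We have shown that high-dimensional convex optimization in the $\ell_1/\ell_\infty$ setting requires $\tilde\Theta(\epsilon^{-2/(1+5\kappa)})$ rounds of polynomially many queries. Parallel queries give at most a logarithmic gain for non-smooth objectives. For every $\kappa>0$ they improve the classical rate by a power of $1/\epsilon$, with only polylogarithmic dependence on the dimension.

Our bounds match only up to logarithmic factors, and only in high dimension. The method queries points outside $X$, and we have not optimized the number of queries per round or the cost of the entropic projections. The smallest $K$ that attains (4), and the complexity in lower dimensions, remain open.
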